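\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{\large\textbf{SYMPLECTIC MONODROMY OF EVEN DIMENSIONAL INTERSECTIONS OF TWO QUADRICS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

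\begin{abstract}
Let $X$ be a smooth intersection of two quadrics of even dimension $n\geq 4$. We prove that the orbifold fundamental group of its moduli space embeds in the symplectic mapping class group of $X$. In particular the symplectic Torelli group contains the pure mapping class group of a sphere with $n+3$ marked points. This inclusion is injective on rational homology and on all lower central quotients. The proof uses the Johnson homomorphisms of the quantum $A_\infty$-algebra of $X$. Monodromy invariance determines the first of them up to a constant, and a count of lines shows that the constant is not zero.
\end{abstract}

\tableofcontents

\section{Introduction}

A family of smooth subvarieties of a projective space is a bundle of symplectic manifolds. Its monodromy therefore takes values in the symplectic mapping class group $\pi_0\Symp(X)$ of a fibre $X$. A basic problem, studied by Seidel in \cite{Sei08a}, is to decide whether the monodromy of the universal family is faithful. The difficulty lies in the elements that act trivially on cohomology.

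We consider this problem for smooth intersections of two quadrics $X\subset\PP^{n+2}$, with the Fubini--Study form. Put $N=n+3$. Let $U$ be the space of pencils of quadrics in $\PP^{n+2}$ whose base locus is smooth of dimension $n$. The orbifold fundamental group of the moduli space is
\[
\Gamma=\pi_1(U)/\operatorname{im}\pi_1(\PGL_N).
\]
A loop of unitary transformations has trivial monodromy, so there is a homomorphism
\[
\rho:\Gamma\longrightarrow\pi_0\Symp(X).
\]
When $n$ is even, $\Gamma$ acts on $H^*(X)$ through a finite group, the Weyl group of type $D_N$ \cite{Rei72}. The kernel of this action is $P=\pi_1(M_{0,N})$, the pure mapping class group of a sphere with $N$ marked points. Thus cohomology sees almost nothing of $\Gamma$. Nor can one appeal to smooth topology, because even dimensional Dehn twists have finite order in the smooth mapping class group \cite{KRW23}.

Two cases have been understood. For $n=2$, Seidel \cite{Sei08a} proved that $\rho$ is injective on $P$, and Evans \cite{Eva11} proved that $\rho(P)$ contains every class acting trivially on cohomology. Both use the geometry of holomorphic curves in real dimension four. For odd $n$, Smith \cite{Smi12} identified a summand of the Fukaya category of $X$ with the Fukaya category of a hyperelliptic curve. Among the consequences is the faithfulness of the action of the genus two mapping class group when $n=3$. To our knowledge the problem has remained open in every even dimension $n\geq4$. We settle these cases.

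\begin{theorem}[Faithfulness]\label{thm-main-intro}(= Theorem \ref{thm-main})
For every even $n\geq4$, the homomorphism $\rho:\Gamma\to\pi_0\Symp(X)$ is injective.
\end{theorem}

Our proof does not compute the Fukaya category. It uses the $A_\infty$-algebra underlying the small quantum cohomology, on which $\pi_0\Symp(X)$ acts up to homotopy. The small quantum cohomology has one non-semisimple factor, whose Koszul dual is
\[
\Lambda=\C\langle x_1,\dots,x_N\rangle/(x_1^2+\dots+x_N^2).
\]
Let $\fo_k$ be the space of derivations of $\Lambda$ that raise word length by $2k$, modulo inner derivations. Then $\fo=\bigoplus_{k\geq1}\fo_k$ is a Lie algebra. For $i\neq j$ define $D_{ij}=D_{ji}\in\fo_1$ by
\begin{equation}\label{eq-Dij}
D_{ij}(x_i)=[x_j^2,x_i],\qquad D_{ij}(x_j)=[x_i^2,x_j],\qquad D_{ij}(x_l)=0\quad(l\neq i,j).
\end{equation}

Let $\cT\subset\pi_0\Symp(X)$ be the \emph{symplectic Torelli group}, the subgroup acting trivially on $H^*(X;\C)$. For a group $G$ we write $L_kG$ for the lower central series, with $L_1G=G$, and $\gr G=\bigoplus_k L_kG/L_{k+1}G$ for the associated Lie ring. Let $T_{ij}\in H_1(P)$ be the class of a loop in which the $i$-th point goes once around the $j$-th.

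\begin{theorem}\label{thm-johnson-intro}(= Proposition \ref{prop-johnson} and Theorem \ref{thm-first})
There is a homomorphism of graded Lie algebras $\theta:\gr\cT\otimes\C\to\fo$ and a constant $\nu\neq0$ such that $\theta(\rho_*T_{ij})=\nu D_{ij}$ for all $i\neq j$.
\end{theorem}

The group $P$ is residually nilpotent, and the $D_{ij}$ satisfy no relations beyond those of $\gr P$. So this first order statement detects every element of $P$. It also gives more than injectivity.

\begin{corollary}\label{cor-intro}(= Corollary \ref{cor-main})
For all $k$ one has $\rho(P)\cap L_k\cT=\rho(L_kP)$. The map $H_*(M_{0,N};\Q)\to H_*(\cT;\Q)$ is injective.
\end{corollary}

We do not determine whether $\rho(P)$ is all of $\cT$.

The filtration used to define $\theta$ is modelled on Johnson's filtration of the Torelli group of a surface \cite{Joh83}. Seidel \cite{Sei97} used quantum Massey products to detect squared Dehn twists, and Blaier \cite{Bla17} introduced a quantum Johnson homomorphism and applied it to a Fano threefold. The derivations \eqref{eq-Dij} are a variant of the special derivations of a free Lie algebra studied by Ihara \cite{Iha90}. Hu \cite{Hu21} used the $D_N$-symmetry together with associativity to reduce the Gromov--Witten invariants of $X$ to a few constants. We apply this technique to a Hochschild cocycle, and we use his explicit basis of the primitive cohomology. The analytic input is the construction of Fukaya, Oh, Ohta and Ono, stated as Theorem \ref{thm-FOOO}.

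Section \ref{sec-prelim} collects the geometry of $X$ and the properties of its quantum $A_\infty$-algebra. Section \ref{sec-johnson} constructs $\theta$. Section \ref{sec-first} computes $\theta(\rho_*T_{ij})$ by symmetry and by counting lines. Section \ref{sec-faithful} deduces faithfulness.

\section{Preliminaries}\label{sec-prelim}

Throughout, $n=2m\geq4$, $N=n+3$, and $r=n-1$ is the Fano index. The variety $X$ is simply connected and has no odd cohomology. We write $h$ for the hyperplane class, $(\ ,\ )$ for the intersection pairing, and $V\subset H^n(X;\C)$ for the primitive cohomology.

\subsection{Planes and the monodromy group}

For distinct $\lambda_1,\dots,\lambda_N\in\C$ put $\varpi_i=\prod_{j\neq i}(\lambda_i-\lambda_j)^{-1}$, and let
\[
X_\lambda=\Big\{\sum_i\varpi_iY_i^2=\sum_i\varpi_i\lambda_iY_i^2=0\Big\}\subset\PP^{N-1}.
\]
We identify a polynomial $f(t)$ of degree at most $m$ with the vector $(f(\lambda_1),\dots,f(\lambda_N))$. Since $\sum_i\varpi_i\lambda_i^k=0$ for $0\leq k\leq 2m+1$, these vectors form an $m$-plane $S\subset X_\lambda$.

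Let $\sigma_i$ change the sign of $Y_i$. It is the reflection attached to the vertex of the $i$-th singular quadric of the pencil. The $\sigma_i$ generate a group $E\cong(\Z/2)^{N-1}$ of automorphisms of $X_\lambda$. For $K\subset\{1,\dots,N\}$ put $\sigma_K=\prod_{i\in K}\sigma_i$ and $S_K=\sigma_KS$. By \cite{Rei72}, every $X$ is projectively equivalent to some $X_\lambda$, and $E$ acts simply transitively on the $m$-planes in $X_\lambda$.

A nonzero polynomial of degree at most $m$ has at most $m$ roots. Applying this to $f+g$ and $f-g$ in an equation $\sigma_Kf=\sigma_{K'}g$, we get
\begin{equation}\label{eq-disjoint}
S_K\cap S_{K'}=\emptyset\quad\text{if the symmetric difference of $K$ and $K'$ has $m+1$ elements.}
\end{equation}

Put $\varepsilon_i=[S]+[\sigma_iS]-\frac12h^m$. By \cite[Section 7.1]{Hu21}, the $\varepsilon_i$ form a basis of $V$, and
\begin{equation}\label{eq-basis}
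(\varepsilon_i,\varepsilon_j)=(-1)^m\delta_{ij},\qquad [S]=\tfrac14h^m+\tfrac12\sum_i\varepsilon_i.
\end{equation}
For $i\neq j$, the span of $S$ and the $i$-th and $j$-th coordinate points cuts out on $X_\lambda$ the four planes $S,\sigma_iS,\sigma_jS,\sigma_i\sigma_jS$. Their classes add up to $h^m$. Hence
\[
\sigma_i\varepsilon_i=\varepsilon_i,\qquad\sigma_j\varepsilon_i=-\varepsilon_i\quad(j\neq i).
\]
So $E$ acts faithfully on $V$, as the group of all even sign changes of the $\varepsilon_i$.

\begin{lemma}\label{lem-group}
The kernel of the action of $\Gamma$ on $H^*(X;\C)$ is $P=\pi_1(M_{0,N})$, and $\Gamma/P\cong E\rtimes\mathfrak S_N$. An element lying over $\pi\in\mathfrak S_N$ sends $\varepsilon_i$ to $\pm\varepsilon_{\pi(i)}$, and acts on $H_1(P)$ by $T_{ij}\mapsto T_{\pi(i)\pi(j)}$. The subgroup $E$ acts on $V$ by the even sign changes.
\end{lemma}

\begin{proof}
Let $\widetilde U\to U$ be the covering that records an ordering of the singular quadrics and an $m$-plane in the base locus. It is Galois with group $E\rtimes\mathfrak S_N$.

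A projective transformation that preserves each singular quadric acts trivially on the pencil and fixes the vertices, so it lies in $E$. Therefore the fibres of $\widetilde U\to M_{0,N}$ are free $\PGL_N$-orbits. The pairs $(X_\lambda,S)$ give local sections, so this map is a principal bundle. It follows that $\widetilde U$ is connected and that $\pi_1(\widetilde U)/\operatorname{im}\pi_1(\PGL_N)=P$. The deck group covers the permutation action on $M_{0,N}$, which gives the action on $H_1(P)$.

Transport along a loop lying over $\pi$ conjugates $\sigma_i$ to $\sigma_{\pi(i)}$, so it sends $\varepsilon_i$ to $\pm\varepsilon_{\pi(i)}$. If $\pi$ is trivial and the loop takes $S$ to $S_K$, then it acts on each $\varepsilon_i$ as $\sigma_K$ does. Hence $\Gamma/P$ acts faithfully on $V$, and $P$ acts trivially.
\end{proof}

The space $H_1(P;\C)$ is spanned by the $T_{ij}$, subject to $\sum_{j\neq i}T_{ij}=0$ for each $i$. It is the irreducible representation of $\mathfrak S_N$ with partition $(N-2,2)$.

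\subsection{The quantum \texorpdfstring{$A_\infty$}{A-infinity}-algebra}\label{sec-Ainfty}

We use the $A_\infty$-algebra of the diagonal $\Delta\subset(X,-\omega)\times(X,\omega)$. The diagonal is relatively spin, with background class $w_2$ of one factor. This structure is unique since $H^1(X;\Z/2)=0$. A $(-J,J)$-holomorphic disc with boundary on $\Delta$ doubles to a $J$-holomorphic sphere in $X$. If the sphere has degree $d$, we say that the disc has degree $d$; its Maslov index is $2rd$. Let $q$ be a variable of degree $2r$.

The following theorem specializes \cite[Theorem A]{FOOO09} to $\Delta$. We state it in the de Rham model of \cite{Fuk10} and \cite[Chapters 21--22]{FOOO20}; see also \cite{Tu14} for the homotopies. Part (iii) is \cite[Theorem 1.9]{FOOO17}. There is no curvature term, because it would be a form of negative degree.

\begin{theorem}[Fukaya--Oh--Ohta--Ono]\label{thm-FOOO}
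A compatible almost complex structure, with a choice of perturbation data, defines an $A_\infty$-structure
\[
\fm_k=\sum_{d\geq0}q^d\fm_{k,d},\qquad k\geq1,\quad \deg\fm_k=2-k,
\]
on $\Omega^*(X)[q]$. A path $(J_\tau)_{0\leq\tau\leq1}$, with perturbation data prescribed at its ends, defines such a structure on $\Omega^*([0,1]\times X)[q]$, called a pseudo-isotopy. They have the following properties.
\begin{enumerate}
\item[(i)] Up to the standard signs, $\fm_{1,0}$ is the exterior derivative and $\fm_{2,0}$ is the wedge product, while $\fm_{k,0}=0$ for $k\geq3$. Restriction to either end of a pseudo-isotopy is a strict quasi-isomorphism.
\item[(ii)] Fix data on $X$. For $\phi\in\Symp(X)$, take a pseudo-isotopy from these data to their pullback by $\phi$. Let $e_0$ be the restriction to $\tau=0$, and let $e_1$ be the restriction to $\tau=1$ followed by $(\phi^{-1})^*$. Then $\phi\mapsto e_1\circ e_0^{-1}$ defines a homomorphism from $\pi_0\Symp(X)$ to the group of homotopy classes of $A_\infty$-autoequivalences. Up to the equivalences given by pseudo-isotopies, it is independent of all choices.
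\item[(iii)] The cohomology of $(\Omega^*(X)[q],\fm)$ is isomorphic to the small quantum cohomology of $X$, as a graded algebra over $\mathbb R[q]$, by a map that is the identity modulo $q$.
\item[(iv)] For $d>0$, the integral of $\fm_{k,d}(a_1,\dots,a_k)\wedge a_{k+1}$ over $[0,1]\times X$ is, up to sign, the virtual integral of $\bigwedge_j\mathrm{ev}_j^*a_j$ over the space $\mathcal M_{k+1,d}$ of pairs $(\tau,u)$. Here $u$ is a stable $(-J_\tau,J_\tau)$-holomorphic disc of degree $d$ with $k+1$ cyclically ordered boundary points.
\end{enumerate}
\end{theorem}

We use the usual normalization of the virtual integral in (iv). Suppose that the $a_j$ are closed, and that every $(\tau,u)$ evaluating into $\prod_j\operatorname{supp}a_j$ has $0<\tau<1$ and is a regular disc with smooth domain. Then, for sufficiently small perturbations, the virtual integral equals the ordinary integral over the regular locus. This follows from Stokes' formula \cite{FOOO20}, since the integrand is closed and compactly supported in that locus.

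From now on we complexify and set $q=1$. We obtain a $\Z/2r$-graded $A_\infty$-algebra $\cA$. Let $A$ be its cohomology. Since $n+1-2r<0$, the operator $\fm_1$ is the exterior derivative, up to sign, on forms of degree at most $n$. The part of $A$ of degree $n$ is $H^n(X;\C)$, and symplectomorphisms act on $h$ and on $H^n(X;\C)$ in the usual way.

By \cite{Bea95}, the commutative algebra $A$ is generated by $h$ and $V$, with relations
\begin{equation}\label{eq-QH}
h^{n+1}=16h^2,\qquad hv=0,\qquad vv'=(v,v')s\qquad(v,v'\in V),
\end{equation}
where $s=\frac14(h^n-16h)$ and the powers are quantum powers. As $m<r$, the quantum power $h^m$ agrees with the classical one. From \eqref{eq-QH} we get
\begin{equation}\label{eq-split}
A=A_0\times A',\qquad A_0=\C e\oplus V\oplus\C s,\qquad A'=\C[h]/(h^{r}-16),
\end{equation}
where $e$ is the unit of $A_0$. The summands of $A_0$ have degrees $0$, $r+1$ and $2$ modulo $2r$. The algebra $A'$ is semisimple and contains $h^m$. Since $h$ and $V$ generate $A$, the group $\cT$ acts trivially on $A$.

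\section{Quantum Johnson homomorphisms}\label{sec-johnson}

In this section we attach an outer derivation of $\Lambda$ to the first nontrivial term of an $A_\infty$-automorphism of $\cA$. We say that a Hochschild cochain $f:A^{\otimes k}\to A$ has \emph{length} $k$ and \emph{total degree} $k+\deg f\in\Z/2r$. We write $\delta$ for the Hochschild differential.

\subsection{The Koszul dual algebra}

For $M\geq3$ put $\Lambda_M=\C\langle x_1,\dots,x_M\rangle/(R)$, where $R=\sum_ix_i^2$. For $\Lambda=\Lambda_N$ we take $x_1,\dots,x_N$ to be the basis of $V^\vee$ dual to the orthonormal basis $(\sqrt{-1})^m\varepsilon_i$. Then $R$ is the intersection pairing.

\begin{lemma}\label{lem-Lambda}
The algebra $\Lambda_M$ is Koszul and has no nonzero central element of positive word length. The elements $x_1,\dots,x_{M-1}$ generate a free subalgebra. The Koszul dual of $\Lambda$ is $A_0$.
\end{lemma}

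\begin{proof}
Change variables so that $R=\xi\eta+\eta\xi+\zeta_1^2+\dots+\zeta_{M-2}^2$, with leading word $\xi\eta$. This word does not overlap itself. So the words avoiding $\xi\eta$ form a basis of $\Lambda_M$, and $\Lambda_M$ is Koszul \cite[Chapter 4]{PP05}, with Hilbert series $(1-Mt+t^2)^{-1}$. The quadratic dual of $\Lambda$ thus has Hilbert series $1+Nt+t^2$, and its product on $V$ is given by the pairing. It is therefore $A_0$.

Multiplication by $\zeta_1$ on either side takes basis words to basis words. Hence a homogeneous element commuting with $\zeta_1$ is a multiple of some $\zeta_1^k$. For $k>0$ the element $\zeta_1^k$ does not commute with $\xi$.

Finally, a nonzero noncommutative polynomial in $x_1,\dots,x_{M-1}$ is nonzero on a general tuple of large complex matrices. For a general tuple, $-\sum_{i<M}x_i^2$ is invertible and so has a square root. This gives a representation of $\Lambda_M$ in which the polynomial does not vanish.
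\end{proof}

\subsection{Hochschild cocycles and outer derivations}

By \eqref{eq-split}, extension of cochains by zero gives isomorphisms $HH^k(A_0,A_0)\cong HH^k(A,A)$ for $k\geq1$. They preserve total degrees and the Gerstenhaber bracket.

\begin{lemma}\label{lem-HH0}
For $k\geq1$, the part of $HH^k(A,A)$ of total degree $0$ vanishes.
\end{lemma}

\begin{proof}
Let $\Lambda^{(k)}$ be the part of $\Lambda$ of word length $k$, and let $v_i\in V$ be the basis dual to the $x_i$. The Koszul resolution computes $HH^*(A_0,A_0)$ by the complex $\Lambda^{(*)}\otimes A_0$, with differential
\[
w\otimes a\longmapsto\sum_i\big(x_iw\otimes v_ia-(-1)^kwx_i\otimes av_i\big),\qquad w\in\Lambda^{(k)}.
\]
The total degree of $w\otimes a$ is $\deg a-kr$. Modulo $r$ this equals $0$, $1$ or $2$, according as $a$ lies in $\C e$, $V$ or $\C s$. Since $r\geq3$, total degree $0$ forces $a\in\C e$ and $k$ even. Then $w\otimes e$ is a cocycle only if $w$ is central, and Lemma \ref{lem-Lambda} gives $w=0$.
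\end{proof}

Let $f$ be a cochain of $A_0$ of length $k\geq2$ and total degree $1$. Since $A_0$ is evenly graded, we may assume that $k$ is odd. Then $f(V^{\otimes k})$ has degree $kr+1\equiv r+1$, so it lies in $V$. Define a derivation $D_f$ of the tensor algebra of $V^\vee$ by
\[
D_f(x)=-x\circ f|_{V^{\otimes k}}\in(V^\vee)^{\otimes k}\qquad(x\in V^\vee).
\]

\begin{lemma}\label{lem-derivation}
For $k\geq1$, the assignment $f\mapsto D_f$ induces a map from the part of $HH^{2k+1}(A,A)$ of total degree $1$ to $\fo_k$. These maps take the Gerstenhaber bracket to the commutator.
\end{lemma}

\begin{proof}
Let $f$ be a cocycle of odd length $l=2k+1$, and let $v_0,\dots,v_l$ be arbitrary elements of $V$. The equation $\delta f=0$ gives
\[
v_0f(v_1,\dots,v_l)+f(v_0,\dots,v_{l-1})v_l=\sum_i\pm(v_i,v_{i+1})f(v_0,\dots,v_{i-1},s,v_{i+2},\dots,v_l).
\]
Take the coefficient of $s$. As a multilinear form, the left side gives $-D_f(R)$, and the right side gives an element of the ideal $(R)$. So $D_f$ descends to $\Lambda$.

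Suppose that $f=\delta u$ with $u$ of total degree $0$. By degree, the restriction of $u$ to $V^{\otimes 2k}$ equals $w\cdot e$ for some $w\in(V^\vee)^{\otimes2k}$. Up to terms with a factor $(v_i,v_{i+1})$,
\[
f(v_1,\dots,v_l)=v_1w(v_2,\dots,v_l)-w(v_1,\dots,v_{l-1})v_l.
\]
Hence $D_f=[w,\,\cdot\,]$ on $\Lambda$.

For cochains of odd length there are no signs in the insertions that define the Gerstenhaber bracket. Transposition reverses the order of insertion, and the minus sign in the definition of $D_f$ then gives $D_{[f,f']}=[D_f,D_{f'}]$.
\end{proof}

\subsection{The Johnson filtration}

Fix a minimal model $(A,\mu)$ of $\cA$, with an $A_\infty$-morphism $p:\cA\to A$ inducing the identity on cohomology. Let $\cG$ be the group of $A_\infty$-automorphisms $g=(g_1,g_2,\dots)$ of $(A,\mu)$. Theorem \ref{thm-FOOO}(ii) gives a homomorphism from $\pi_0\Symp(X)$ to $\cG$ modulo homotopy. The image $g$ of $\phi$ is characterized by
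\begin{equation}\label{eq-g}
p\circ e_1\simeq g\circ p\circ e_0.
\end{equation}

The component $g_j$ has degree $1-j$, so it vanishes for even $j$. For $k\geq1$ put
\[
\cG^k=\{g\in\cG: g_1=\mathrm{id},\ g_j=0\text{ for }1<j\leq2k\}.
\]
For $g\in\cG^k$, the $A_\infty$-equation of length $2k+2$ says that $g_{2k+1}$ is a Hochschild cocycle. It has total degree $1$. View the elements of $\cG$ as automorphisms of the bar coalgebra and compare leading terms. This shows that $g\mapsto g_{2k+1}$ is additive on $\cG^k$, that $[\cG^k,\cG^l]\subset\cG^{k+l}$, and that the leading term of a commutator is the Gerstenhaber bracket of the leading terms.

\begin{lemma}\label{lem-homotopy}
If $g\in\cG^k$ is homotopic to the identity, then $g_{2k+1}$ is a Hochschild coboundary.
\end{lemma}

\begin{proof}
Let $\partial$ be the differential on pre-natural transformations from $\mathrm{id}$ to $g$. A homotopy is a sequence $H=(H_j)_{j\geq1}$ of cochains of total degree $0$ with $g-\mathrm{id}=\pm\partial H$; see \cite[Section 1h]{Sei08b}. The operator $\partial$ raises length by at least one. Since $g_1=\mathrm{id}$, the part that raises length by exactly one is $\pm\delta$.

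Let $H_j$ be the first nonzero component. By parity $j$ is even. If $j<2k$, then $\delta H_j=0$, so $H_j=\delta u$ by Lemma \ref{lem-HH0}. Adding $\pm\partial u$ to $H$ removes this component and does not change $\partial H$. After finitely many steps $H_j=0$ for all $j<2k$, and then $g_{2k+1}=\pm\delta H_{2k}$.
\end{proof}

\begin{proposition}\label{prop-johnson}
There are homomorphisms $\theta_k:L_k\cT/L_{k+1}\cT\to\fo_k$ which form a homomorphism of Lie algebras $\theta:\gr\cT\otimes\C\to\fo$. It is $\Gamma$-equivariant, where $\Gamma$ acts on $\cT$ by conjugation through $\rho$ and on $\fo$ through its action on $V$.
\end{proposition}

\begin{proof}
The group $\cT$ acts trivially on $A$, so its elements are represented in $\cG^1$. Hence an element of $L_k\cT$ is represented by some $g\in\cG^k$. Apply Lemma \ref{lem-derivation} to the class of $g_{2k+1}$. By Lemma \ref{lem-homotopy} the result does not depend on the representative. The remarks above give additivity and compatibility with brackets.

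Conjugation by an element of $\cG$ acts on leading terms through its linear part. For an element coming from $\Gamma$, that linear part fixes $h$ and acts on $V$ by the monodromy. This gives the equivariance.
\end{proof}

\section{The first Johnson homomorphism}\label{sec-first}

In this section we compute $\theta_1$ on the image of $P$.

\begin{theorem}\label{thm-first}
There is a constant $\nu\neq0$ such that $\theta_1(\rho_*T_{ij})=\nu D_{ij}$ for all $i\neq j$.
\end{theorem}

The theorem follows from Propositions \ref{prop-shape} and \ref{prop-nonzero} below.

\subsection{Reduction to one constant}

\begin{proposition}\label{prop-shape}
There is a constant $\nu\in\C$ such that $\theta_1(\rho_*T_{ij})=\nu D_{ij}$ for all $i\neq j$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-group} and Proposition \ref{prop-johnson}, the map $\theta_1\rho_*:H_1(P;\C)\to\fo_1$ takes values in the invariants $\fo_1^E$, and it is $\mathfrak S_N$-equivariant.

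We first find generators of $\fo_1^E$. By averaging, an invariant class lifts to an $E$-invariant derivation $D$ of the tensor algebra with $D(R)\in(R)$. Since $N>4$, a monomial tensor with four indices is invariant under all even sign changes only if each index occurs an even number of times. Thus
\[
D(x_a)=\sum_{b\neq a}\big(\alpha_{ab}x_b^2x_a+\beta_{ab}x_ax_b^2+\gamma_{ab}x_bx_ax_b\big)+c_ax_a^3,
\]
\[
D(R)=\sum_a\big(u_aRx_a^2+u'_ax_a^2R+z_ax_aRx_a\big)
\]
for some complex coefficients. Subtracting $u_aRx_a+u'_ax_aR$ from $D(x_a)$ does not change the class of $D$. After this subtraction we may assume that $u_a=u'_a=0$.

Now $D(R)=\sum_a\big(x_aD(x_a)+D(x_a)x_a\big)$. For $a\neq b$, compare the coefficients of the words $x_ax_b^2x_a$, $x_a^2x_b^2$, $x_ax_bx_ax_b$ and $x_a^4$. We obtain
\[
\alpha_{ab}+\beta_{ab}=z_a,\qquad\beta_{ab}+\alpha_{ba}=0,\qquad\gamma_{ab}+\gamma_{ba}=0,\qquad2c_a=z_a.
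\]
The first two equations give $z_a=\alpha_{ab}-\alpha_{ba}=-z_b$ for all $a\neq b$. So all $z_a$ and $c_a$ vanish, $\alpha$ is symmetric, and $\beta=-\alpha$. Therefore $\fo_1^E$ is spanned by the $D_{ab}$ and by the derivations $D'_{ab}=-D'_{ba}$ given by
\[
D'_{ab}(x_a)=x_bx_ax_b,\qquad D'_{ab}(x_b)=-x_ax_bx_a,\qquad D'_{ab}(x_l)=0\quad(l\neq a,b).
\]

On $\Lambda$ we have $\sum_{b\neq a}D_{ab}=[x_a^2,\,\cdot\,]$. So $T_{ab}\mapsto D_{ab}$ defines an equivariant map $\iota:H_1(P;\C)\to\fo_1^E$. Its cokernel is a quotient of $\bigwedge^2\C^N$, whose constituents have partitions $(N-1,1)$ and $(N-2,1,1)$. Since $H_1(P;\C)$ is irreducible with partition $(N-2,2)$, Schur's lemma shows that $\theta_1\rho_*$ is a multiple of $\iota$.
\end{proof}

\subsection{Lines meeting four planes}

Fix a subset $I\subset\{5,\dots,N\}$ with $m-1$ elements. On $X_\lambda$ consider the cycles
\begin{equation}\label{eq-cycles}
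Z_1=S_{I\cup\{1\}}-S_{I\cup\{3\}},\quad Z_2=S_{\{2\}},\quad Z_3=S_{I\cup\{3\}}-S_{I\cup\{2,3,4\}},\quad Z_4=S_{\{4\}}.
\end{equation}
By \eqref{eq-disjoint}, the supports of $Z_j$ and $Z_{j+1}$ are disjoint for every $j\in\Z/4$. The classes of $Z_1$ and $Z_3$ are primitive.

\begin{lemma}\label{lem-lines}
There is exactly one line in $X_\lambda$ with four distinct marked points $p_j\in\operatorname{supp}Z_j$. It is given by
\[
p_j=(t-\lambda_j)\prod_{i\in I}(t-\lambda_i),\qquad j=1,\dots,4.
\]
The point $p_j$ lies only on the first plane listed in $Z_j$, and the solution is infinitesimally rigid.
\end{lemma}

\begin{proof}
Choose vectors $p_2=\sigma_2f$ and $p_4=\sigma_4g$, with $f,g$ nonzero polynomials of degree at most $m$. Then $p_j=p_2+\kappa_jp_4$ for $j=1,3$, where $\kappa_1$, $\kappa_3$ and $\kappa_1-\kappa_3$ are nonzero.

Suppose that $\sigma_2f+\kappa\sigma_4g=\sigma_Ku$ with $\kappa\neq0$ and $\deg u\leq m$. Here $K$ is $I\cup\{i\}$ or $I\cup\{i,2,4\}$, with $i\in\{1,3\}$. There are $m+1$ indices outside $I\cup\{i,2,4\}$, and these coordinates show that $u=f+\kappa g$. The coordinates in $I\cup\{i\}$ then give
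\begin{equation}\label{eq-vanish}
(f+\kappa g)(\lambda_l)=0\qquad\text{for }l\in I\cup\{i\}.
\end{equation}
The coordinates $2$ and $4$ give
\begin{equation}\label{eq-24}
\begin{cases}
f(\lambda_2)=g(\lambda_4)=0,&\text{if }K=I\cup\{i\},\\
f(\lambda_4)=g(\lambda_2)=0,&\text{if }K=I\cup\{i,2,4\}.
\end{cases}
\end{equation}

Apply \eqref{eq-vanish} to $p_1$ and $p_3$. Since $\kappa_1\neq\kappa_3$, both $f$ and $g$ vanish at $\lambda_l$ for $l\in I$. Applying \eqref{eq-24} to $p_1$ gives $f(\lambda_2)=g(\lambda_4)=0$. So, after rescaling,
\[
f=(t-\lambda_2)\prod_{i\in I}(t-\lambda_i),\qquad g=(t-\lambda_4)\prod_{i\in I}(t-\lambda_i).
\]
Since $f(\lambda_4)\neq0$, the point $p_3$ is not on $S_{I\cup\{2,3,4\}}$. So it is on $S_{I\cup\{3\}}$, and \eqref{eq-vanish} determines $\kappa_3$. Since $\kappa_1\neq\kappa_3$, the point $p_1$ is not on $S_{I\cup\{3\}}$. So it is on $S_{I\cup\{1\}}$, and \eqref{eq-vanish} determines $\kappa_1$. This yields the stated points. Conversely, they are distinct, lie on the required planes, and span a line in $S$.

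For this choice of planes the argument divides only by $2$, by $\kappa_1$, $\kappa_3$, $\kappa_1-\kappa_3$, and by differences of the $\lambda_i$. It is therefore valid over $\C[\epsilon]/(\epsilon^2)$, which proves the rigidity.
\end{proof}

The points $p_1,\dots,p_4$ have the same cross-ratio as $\lambda_1,\dots,\lambda_4$. They lie on a circle, in this cyclic order, exactly when
\begin{equation}\label{eq-chi}
\chi(\lambda)=\frac{(\lambda_1-\lambda_2)(\lambda_3-\lambda_4)}{(\lambda_1-\lambda_4)(\lambda_3-\lambda_2)}
\end{equation}
is a negative real number.

Every line in $X_\lambda$ is unobstructed. Indeed its normal bundle is a subbundle of $\mathcal O(1)^{n+1}$ of rank $n-1$ and degree $n-3$, so each summand has degree at least $-1$. The space of lines with four distinct marked points is thus smooth of dimension $2n=4m$. Lemma \ref{lem-lines} says that its evaluation map to $X_\lambda^4$ meets $Z_1\times\dots\times Z_4$ transversely in a single point.

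\subsection{A nonzero quantum Massey product}

\begin{proposition}\label{prop-nonzero}
We have $\theta_1(\rho_*T_{12})\neq0$.
\end{proposition}

\begin{proof}
Let $\lambda(\tau)$, $0\leq\tau\leq1$, be a loop in which $\lambda_1$ runs along a small circle around $\lambda_2$ and the other points stay fixed. Then $\chi(\lambda(\tau))$ runs along a circle around $0$. It crosses the negative real axis once, transversely. We choose the base point so that this happens at an interior value of $\tau$.

Put $X=X_{\lambda(0)}$ and choose a smooth family of symplectomorphisms $\phi_\tau:X\to X_{\lambda(\tau)}$ with $\phi_0=\mathrm{id}$. Let $J_\tau$ be the pullback of the complex structure. The monodromy $\phi=\phi_1$ belongs to $\cT$. Let $g\in\cG^1$ represent it. Let $z_j\in H^n(X;\C)$ be the class of $Z_j$. By \eqref{eq-QH} and the disjointness of consecutive cycles,
\begin{equation}\label{eq-products}
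z_1z_2=z_2z_3=0\ \text{ in }A,\qquad(z_j,z_{j+1})=0\ \text{ for }j\in\Z/4.
\end{equation}
We will show that
\begin{equation}\label{eq-goal}
\big(g_3(z_1,z_2,z_3),z_4\big)=\pm1.
\end{equation}

\emph{Step 1: a count of discs.} The planes $S_K$ sweep out closed submanifolds of the total space of the family over the circle. Using Thom forms of these submanifolds, we get closed $n$-forms dual to the four families of cycles $Z_j$. Let $a_1,\dots,a_4$ be their pullbacks to $[0,1]\times X$. Then $e_0a_j=e_1a_j$. We take the supports so small that those of $a_j$ and $a_{j+1}$ are disjoint for all $j\in\Z/4$.

A stable disc of degree $1$ has exactly one nonconstant component. Suppose that its domain is singular. Then either all its disc components are constant, or some constant disc component carries two consecutive marked points. In both cases it does not evaluate into $\prod_j\operatorname{supp}a_j$.

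A disc of degree $1$ with smooth domain and four boundary points is the same as a line with four points on a circle in cyclic order. Such a disc is regular, because the line is unobstructed. By Lemma \ref{lem-lines} and the choice of the loop, exactly one point of $\mathcal M_{4,1}$ evaluates into the four cycles. It does so transversely and has $0<\tau<1$. By compactness, after shrinking the supports, no disc with $\tau\in\{0,1\}$ evaluates into $\prod_j\operatorname{supp}a_j$. We now choose the perturbations sufficiently small. Theorem \ref{thm-FOOO}(iv) gives
\begin{equation}\label{eq-count}
\int_{[0,1]\times X}\fm_{3,1}(a_1,a_2,a_3)\wedge a_4=\pm1.
\end{equation}

\emph{Step 2: a defining system.} Let $\mathfrak n$ be the algebra of strictly upper triangular $4\times4$ matrices, with the $(i,j)$ matrix unit in degree $(j-i)(1-n)$. For an $A_\infty$-algebra $\mathcal B$, a Maurer--Cartan element of $\mathcal B\otimes\mathfrak n$ consists of cocycles $b_1,b_2,b_3$ and elements $u,v,w$ with
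\begin{equation}\label{eq-MC}
\begin{gathered}
\fm_1u=\pm\fm_2(b_1,b_2),\qquad\fm_1v=\pm\fm_2(b_2,b_3),\\
\fm_1w=\pm\fm_3(b_1,b_2,b_3)\pm\fm_2(u,b_3)\pm\fm_2(b_1,v).
\end{gathered}
\end{equation}
The signs are universal and will not matter. Modulo $2r$, the elements $b_j$ and $w$ have degree $n$, and $u,v$ have degree $1$.

We solve \eqref{eq-MC} in the pseudo-isotopy, with $b_j=a_j$. Since $a_1\wedge a_2=0$, we have $\fm_2(a_1,a_2)=\fm_{2,1}(a_1,a_2)$, which is a closed $2$-form. It is exact by \eqref{eq-products}, so we can take $u$ to be a $1$-form. The form $e_1u-e_0u$ is closed, and hence exact. Adding an exact form to $u$, we arrange that $e_0u=e_1u$. We choose $v$ in the same way.

All other terms having negative degree, the right side of the last equation in \eqref{eq-MC} is the $(n+1)$-form
\[
\eta=\pm\fm_{3,1}(a_1,a_2,a_3)\pm u\wedge a_3\pm a_1\wedge v.
\]
It is closed by the $A_\infty$-relations. Since $H^{n+1}(X;\C)=0$, we can take $w$ to be an $n$-form with $dw=\pm\eta$. As $e_0$ and $e_1$ are strict morphisms, $e_0\eta=e_1\eta$. So $y=e_1w-e_0w$ is closed. We have $a_3\wedge a_4=a_1\wedge a_4=0$, so Stokes' theorem and \eqref{eq-count} give
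\begin{equation}\label{eq-y}
([y],z_4)=\pm\int_{[0,1]\times X}\eta\wedge a_4=\pm1.
\end{equation}

\emph{Step 3: passage to the minimal model.} Since $A$ is evenly graded, a Maurer--Cartan element of $A\otimes\mathfrak n$ has $u=v=0$. We write it as $(b_1,b_2,b_3;w)$. An element of degree $0$ in $A\otimes\mathfrak n$ has entries only on the second superdiagonal. Hence a gauge equivalence fixes the $b_j$ and changes $w$ by an element of $b_1A+Ab_3$.

Push forward the element of Step 2 along $p\circ e_0$ and along $p\circ e_1$. The results have the form
\[
(z_1,z_2,z_3;w_0)\qquad\text{and}\qquad(z_1,z_2,z_3;w_0+[y]).
\]
The automorphism $g$ takes the first to $(z_1,z_2,z_3;w_0\pm g_3(z_1,z_2,z_3))$. Homotopic $A_\infty$-morphisms induce the same map on gauge equivalence classes \cite[Section 4.3]{FOOO09}. So \eqref{eq-g} gives
\[
[y]\equiv\pm g_3(z_1,z_2,z_3)\pmod{z_1A+Az_3}.
\]
By \eqref{eq-QH}, the part of $z_1A+Az_3$ of degree $n$ is $\C z_1+\C z_3$. It is orthogonal to $z_4$. Thus \eqref{eq-y} proves \eqref{eq-goal}.

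\emph{Step 4: the outer derivation.} By \eqref{eq-products} and the orthogonality just used, the functional $f\mapsto(f(z_1,z_2,z_3),z_4)$ vanishes on Hochschild coboundaries of total degree $1$. So in \eqref{eq-goal} we may replace $g_3$ by a cohomologous cocycle $f$ of $A_0$. Let $\bar z_j\in V$ be the primitive part of $z_j$. Since $h^m\in A'$, we get
\[
D_f\big((\bar z_4,\,\cdot\,)\big)(\bar z_1,\bar z_2,\bar z_3)=\pm1.
\]
Consecutive $\bar z_j$ are orthogonal, because $z_1$ and $z_3$ are primitive. Hence the left side would vanish if $D_f$ were an inner derivation plus a derivation with values in $(R)$. So $D_f$ is nonzero in $\fo_1$.
\end{proof}

\begin{remark}
The two halves of the computation can be checked against each other. By \eqref{eq-basis}, the functional in Step 4 takes one nonzero value on $D_{12}$ and $D_{34}$, the opposite value on $D_{14}$ and $D_{23}$, and the value zero on all other $D_{ij}$. These values are proportional to the winding numbers of \eqref{eq-chi} along the $T_{ij}$.
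\end{remark}

\section{Faithfulness of the monodromy}\label{sec-faithful}

In this section we pass from the first Johnson homomorphism to the whole group. For $M\geq3$ put $P_M=\pi_1(M_{0,M})$, so that $P_3$ is trivial and $P_N=P$. For $M\geq4$, forgetting the last point gives a split extension
\[
1\to F_M\to P_M\to P_{M-1}\to1.
\]
The group $F_M$ is free, $H_1(F_M)$ has basis $T_{1M},\dots,T_{M-2,M}$, and $P_{M-1}$ acts trivially on $H_1(F_M)$. By Falk and Randell \cite{FR85,FR88}, the sequence
\begin{equation}\label{eq-FR}
0\to\gr F_M\to\gr P_M\to\gr P_{M-1}\to0
\end{equation}
is exact, $\gr P_M$ is torsion free, and $\bigcap_kL_kP_M=1$.

\subsection{The Lie algebra generated by the \texorpdfstring{$D_{ij}$}{Dij}}

Formula \eqref{eq-Dij} defines derivations of every $\Lambda_M$.

\begin{proposition}\label{prop-injective}
Let $M\geq3$. Suppose that $\Theta$ is a Lie algebra homomorphism from $\gr P_M\otimes\C$ to the outer derivations of $\Lambda_M$ with $\Theta(T_{ij})=D_{ij}$ for all $i\neq j$. Then $\Theta$ is injective.
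\end{proposition}

\begin{proof}
We use induction on $M$, the case $M=3$ being trivial. Let $\mathfrak a\subset\Lambda_M$ be the ideal generated by $x_M$, and put $\Lambda'=\Lambda_M/\mathfrak a=\Lambda_{M-1}$. Each $D_{ij}$ preserves $\mathfrak a$. It induces $D_{ij}$ on $\Lambda'$ if $i,j<M$, and zero otherwise. By \eqref{eq-FR}, $\Theta$ therefore induces a homomorphism of the same kind for $M-1$, which is injective by induction. Thus $\ker\Theta\subset\gr F_M\otimes\C$.

The latter is the free Lie algebra on $T_{1M},\dots,T_{M-2,M}$. Let $u$ be a homogeneous Lie polynomial representing an element of $\ker\Theta$. Then
\begin{equation}\label{eq-inner}
u(D_{1M},\dots,D_{M-2,M})=[w,\,\cdot\,]
\end{equation}
for some homogeneous $w\in\Lambda_M$ of positive length. The image of $w$ in $\Lambda'$ is central. So $w\in\mathfrak a$ by Lemma \ref{lem-Lambda}.

We have $\Lambda_M/\mathfrak a^2=\Lambda'\oplus\Lambda'x_M\Lambda'$, where the second summand is a free $\Lambda'$-bimodule of rank one. On this quotient, $D_{iM}$ kills $\Lambda'$ and sends $x_M$ to $[x_i^2,x_M]$. Hence the left side of \eqref{eq-inner} sends $x_M$ to $\pm[\bar u,x_M]$, where
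\[
\bar u=u(x_1^2,\dots,x_{M-2}^2)\in\Lambda'.
\]
The right side sends $x_M$ into $\mathfrak a^2$. Therefore $\bar u\otimes1=1\otimes\bar u$. As $\bar u$ has positive length, $\bar u=0$. By Lemma \ref{lem-Lambda}, the elements $x_1^2,\dots,x_{M-2}^2$ generate a free associative subalgebra of $\Lambda'$. So $u=0$.
\end{proof}

\subsection{Proof of faithfulness}

\begin{theorem}\label{thm-main}
For every even $n\geq4$, the homomorphism $\rho:\Gamma\to\pi_0\Symp(X)$ is injective.
\end{theorem}

\begin{proof}
By Theorem \ref{thm-first}, the maps $\nu^{-k}\theta_k\rho_*$ form a Lie algebra homomorphism $\gr P\otimes\C\to\fo$ that sends $T_{ij}$ to $D_{ij}$. It is injective by Proposition \ref{prop-injective}.

By Lemma \ref{lem-group}, the kernel of $\rho$ is contained in $P$. Let $\gamma\in P$ be nontrivial. There is a $k$ with $\gamma\in L_kP\setminus L_{k+1}P$. Since $\gr P$ is torsion free, the class of $\gamma$ in $\gr P\otimes\C$ is not zero. Hence $\theta_k(\rho(\gamma))\neq0$, and so
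\begin{equation}\label{eq-depth}
\rho(\gamma)\notin L_{k+1}\cT.
\end{equation}
In particular $\rho(\gamma)\neq1$.
\end{proof}

\begin{corollary}\label{cor-main}
For all $k$ one has $\rho(P)\cap L_k\cT=\rho(L_kP)$. The map $H_*(M_{0,N};\Q)\to H_*(\cT;\Q)$ is injective.
\end{corollary}

\begin{proof}
The first statement is \eqref{eq-depth}. Since $\theta_1\rho_*$ is injective on $H_1(P;\C)$, every homomorphism $P\to\C$ extends to $\cT$. The space $M_{0,N}$ is aspherical. It is the complement of a hyperplane arrangement, so its cohomology ring is generated in degree one. Hence $H^*(\cT;\C)\to H^*(M_{0,N};\C)$ is surjective, and the second statement follows by duality.
\end{proof}

\end{document}
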